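\documentclass[10pt,openany]{amsbook}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[chapter]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{section}{chapter}
\numberwithin{equation}{chapter}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Ban}{\mathrm{Ban}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\Cond}{\mathrm{Cond}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\bary}{bar}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\dv}{div}

\begin{document}
\frontmatter
\title{Local Convexity in Derived Analytic Geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
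We compare the homological algebra of Banach spaces, on which bornological derived geometry is built, with that of condensed abelian groups. We prove that weak* duality identifies $\Ext^n(Z,Y)$ with the corresponding condensed group, for all $n$ and all Banach spaces $Z$, whenever $Y$ has non-trivial type or is the predual of a von Neumann algebra. In particular the compact objects of $D(\Ind(\Ban))$ embed contravariantly and fully faithfully in the condensed derived category. In degree one the question is a form of the three-space problem for local convexity. There we extend the Kalton--Roberts theorem to all $C^*$-algebras, and we disprove Kalton's conjecture that a Banach space is a $K$-space whenever its dual has finite cotype.
\end{abstract}

\maketitle
\tableofcontents
\mainmatter

\chapter{Introduction}

\section{Background and Motivation}

\subsection*{Two Foundations for Analytic Geometry}
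Kelly \cite{Kelly} constructs monoidal projective model structures on complexes of ind-Banach spaces and of complete bornological spaces. His aim is a base for derived analytic geometry with a good theory of quasi-coherent sheaves. That geometry is developed in \cite{BKK}; see also \cite{BHK}. The derived category $D(\Ind(\Ban))$ is generated by the compact projective objects $\ell_1(I)$, so local convexity is built into it from the start.

Clausen and Scholze \cite{S1,S2,CS} work instead in the abelian category $\Cond$ of condensed abelian groups. The derived category of their liquid vector spaces is a full subcategory of $D(\Cond)$ (\cite{S2}, Theorem 6.5). A Banach space $Y$ gives a liquid vector space $Y^\vee$, its dual with the weak* topology on bounded sets. The functor $Y\mapsto Y^\vee$ is exact and fully faithful, so there are comparison maps
\begin{equation}\label{eq:comp}
\Ext^n_{\Ban}(Z,Y)\longrightarrow \Ext^n_{\Cond}(Y^\vee,Z^\vee).
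\end{equation}
The left-hand side is also $\Hom(Z,Y[n])$ in $D(\Ind(\Ban))$.

These maps are not always bijective. Ribe \cite{Ribe} constructed an extension of $\ell_1$ by $\R$ which is not locally convex. Its condensed version shows that \eqref{eq:comp} is not onto for $n=1$, $Z=\R$ and $Y=C(S)$, with $S$ an infinite profinite set. This is why the liquid theory gives up local convexity (\cite{S2}, Lecture V). It leaves a basic question about the bornological foundation. Are its $\Ext$ groups an artefact of allowing only convex spaces, or do they agree with the condensed ones, at least on its own generators?

\subsection*{The Three-Space Problem}
The degree one part of the question has a classical counterpart. A Banach space $X$ is a \textbf{$K$-space} if every exact sequence $0\to\R\to E\to X\to0$ of quasi-Banach spaces splits. Kalton \cite{Ka1} proved that spaces of non-trivial type are $K$-spaces. Kalton and Roberts \cite{KR} proved the same for $\mathcal L_\infty$-spaces, which include the commutative $C^*$-algebras. By Ribe's example the dual of a $K$-space has finite cotype, and Kalton conjectured the converse; see \cite{Ka2,CC}. To our knowledge this has been open even for the compact operators on $\ell_2$.

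Less is known in higher degrees. The Banach and quasi-Banach versions of $\Ext^2$ are compared in \cite{CCG}, and \cite{C5} shows that $\Ext^2(\ell_1,\R)\ne0$ in quasi-Banach spaces. The main theorem of the liquid theory gives vanishing in all positive degrees, but for spaces of $p$-measures with $p<1$, which are not locally convex. We know of no earlier result on the bijectivity of \eqref{eq:comp} in degrees $n\ge2$ for an infinite dimensional $Y$.

\section{Goals and Layout}

\subsection*{Comparison in All Degrees}
In Chapter \ref{ch:gen} we compute the right-hand side of \eqref{eq:comp} by continuous cochains, and reduce its vanishing to a statement about mean zero functions on large finite sets. In Chapter \ref{ch:comp} we verify that statement in two cases and obtain our main result.

\begin{thm}[Theorem \ref{thm:main}]
Let $Y$ be a Banach space which has non-trivial type or is the predual of a von Neumann algebra. Then \eqref{eq:comp} is bijective for every Banach space $Z$ and every $n\ge0$.
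\end{thm}

This covers $L_p(\mu)$ and the Schatten classes $S_p$ for $1\le p<\infty$, and the dual of every $C^*$-algebra. For example, if $W$ is $\ell_2$, $\ell_\infty$ or $B(\ell_2)$ with its weak* topology, then $\Ext^n_{\Cond}(W,\R)=0$ for all $n\geq1$. Since the spaces $\ell_1(I)$ are covered, we get an answer to the question above.

\begin{cor}[Corollary \ref{cor:compact}]
Duality embeds the opposite of the category of bounded complexes of projective Banach spaces, that is of the compact objects of $D(\Ind(\Ban))$, fully faithfully in $D(\Cond)$.
\end{cor}

These results concern morphisms. We make no claim that duality respects tensor products.

\subsection*{Degree One}
Chapter \ref{ch:three} deals with the three-space problem.

\begin{thm}[Theorem \ref{thm:cstar}]
Every $C^*$-algebra is a $K$-space.
\end{thm}

All the spaces $Y$ in the main theorem have finite cotype. Kalton's conjecture suggests that this is the correct general hypothesis, but it is not.

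\begin{thm}[Theorem \ref{thm:counter}]
There is a separable Banach space $X$ which is not a $K$-space, although $Y=X^*$ has cotype $q$ for every $q>2$. Moreover $\Ext^1_{\Cond}(Y^\vee,\R)\neq0$.
\end{thm}

The example rests on the fact that the dual of a H\"older space over an arbitrary metric space has finite cotype. We do not know whether there is an example with $Y$ of cotype exactly $2$.

Several ideas are borrowed. Computing condensed $\Ext$ groups by functorial resolutions and scaling homotopies follows Breen, Deligne and Clausen--Scholze (\cite{S1}, Lecture IV). Expanding graphs, in the form of concentrators, were brought to the three-space problem by Kalton and Roberts. Transferring a spectral gap along a Mazur map is an idea used by Ozawa \cite{Oz}. Our use of the fixed point theorem of \cite{BGM} is modelled on the treatment of products of groups in \cite{BBBS}, Section 2.4. Appendix \ref{app} states the results on Banach spaces which we quote.

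\section{Notation and Conventions}
\begin{itemize}
\item Banach spaces are real, and complex ones are regarded as real; see Remark \ref{rem:complex}. All short exact sequences in $\Ban$ are admissible.
\item $Y^\vee(S)$ is the group of weak* continuous maps $S\to Y^*$. Thus $Y^\vee$ is the union of its compact balls. Such objects are called \textbf{Smith spaces}. As a condensed group, $\ell_\infty(I)$ always means $\ell_1(I)^\vee$.
\item $\E_v$ is the average over a finite set, and $\E$ is the expectation in any other random variable. The symbols $\varepsilon_a$ are independent random signs.
\item For a function $c$ and a measure $z$ we write $c(z)=\int c\,dz$.
\end{itemize}

\chapter{Smith Space Generalities}\label{ch:gen}

In this chapter we set up the cochains used later and prove a criterion for their cohomology to vanish.

\section{The Comparison Map}

A morphism $Y^\vee\to Z^\vee$ is an additive map which is weak* continuous on balls. It is therefore linear, and it is the adjoint of an operator $Z\to Y$ by the Banach--Dieudonn\'e theorem. The functor $(-)^\vee$ is exact by the Hahn--Banach theorem, because a surjection of compact Hausdorff spaces is an epimorphism of condensed sets.

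\begin{defn}
A Banach space $Y$ is \textbf{comparable} if $\Ext^j_{\Cond}(Y^\vee,\ell_\infty(I))=0$ for all sets $I$ and all $j\ge1$.
\end{defn}

\begin{prop}\label{prop:shift}
If $Y$ is comparable then \eqref{eq:comp} is bijective for all $Z$ and $n$.
\end{prop}

\begin{proof}
The case $n=0$ was explained above. Choose an exact sequence $0\to Z'\to\ell_1(I)\to Z\to0$. Both sides of \eqref{eq:comp} vanish on $\ell_1(I)$ in positive degrees. The claim follows by induction from the two long exact sequences.
\end{proof}

\section{Cochains}

For the rest of the chapter fix $j\ge1$ and a Smith space $W$, and put
\[
m=j+2,\qquad n=m+j=2m-2 .
\]
For a vector space $G$, let $K(G)$ be the simplicial vector space whose $e$-simplices are the normalised $G$-valued $m$-cocycles on $\Delta^e$. It is a $K(G,m)$. Its Moore complex is $G$ concentrated in degree $m$, and each $K(G)_e$ is a finite power of $G$.

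The norm of a simplex of $K(W)$ is the largest norm of its values. Faces and degeneracies do not increase it. So the simplices of norm at most $r$ form a simplicial compact Hausdorff space $K_r(W)$.

\begin{defn}
$C^e(W;I)$ is the space of families $c=(c_i)_{i\in I}$ of real functions on $K(W)_e$ which vanish at $0$, are continuous on each $K_r(W)_e$, and satisfy
\[
\|c\|_r:=\sup_{i}\,\sup_{x\in K_r(W)_e}|c_i(x)|<\infty\quad\text{for all }r .
\]
The differential is $\delta=\sum_a(-1)^ad_a^*$. If $I$ is a point we omit it and speak of \textbf{scalar} cochains.
\end{defn}

By Tietze's theorem a continuous function on $K_r(W)_e$ extends to all of $K(W)_e$, continuously on balls and with the same bound. The normalisation at $0$ is harmless, since $\delta(b-b(0))=\delta b-(\delta b)(0)$.

\begin{prop}\label{prop:cochains}
There is an isomorphism $H^n(C^\bullet(W;I))\cong\Ext^j_{\Cond}(W,\ell_\infty(I))$, natural in $W$.
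\end{prop}

\begin{proof}
For a $\Q$-vector space $G$, the reduced rational homology of $K(G)$ is $G$ in degree $m$ and zero in all other degrees below $2m$. Apply this to $W(S)$, for $S$ extremally disconnected, and sheafify. The complex $\widetilde\Q[K(W)]$ of reduced chains then has homology $W$ in degree $m$ and no other homology below degree $2m$. Writing $T=\ell_\infty(I)$, we get
\[
\Ext^j(W,T)=H^n R\Hom(\widetilde\Q[K(W)],T).
\]
As $T$ is a $\Q$-vector space, it remains to see that $K(W)_e$ has no higher cohomology with coefficients in $T$.

Let $S$ be compact Hausdorff and $S_\bullet\to S$ a hypercover by extremally disconnected sets. The complex $0\to C(S)\to C(S_0)\to C(S_1)\to\cdots$ is exact by \cite{S1}, Theorem 3.3. By the open mapping theorem it stays exact after applying $\ell_\infty(I;-)$. Thus $R\Gamma(S,T)=\ell_\infty(I;C(S))$. Finally $K(W)_e$ is the union of the $K_r(W)_e$ for $r\in\N$, and the restriction maps are onto by Tietze's theorem.
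\end{proof}

\begin{lem}[Additivity]\label{lem:add}
Let $q_1,\dots,q_k\in\Q$ and $m\le e\le n$. There is a finite rational combination $H$ of maps $K(W^k)_{e-1}\to K(W)_e$, each given by a rational matrix, such that every cocycle $c\in C^e(W;I)$ satisfies
\[
c\Big(\sum_aq_ax_a\Big)-\sum_aq_a\,c(x_a)=\delta(H^*c)(x_1,\dots,x_k).
\]
\end{lem}

\begin{proof}
Work with functors of a finite dimensional $\Q$-vector space $G$. By the Yoneda lemma the functors $\widetilde\Q[G^s]$ are projective, and natural transformations between them are finite combinations of matrices. The chain map
\[
\Big(\sum q_a\mathrm{pr}_a\Big)_*-\sum q_a(\mathrm{pr}_a)_*:\ \widetilde\Q[K(G^k)]\to\widetilde\Q[K(G)]
\]
is zero on $H_m$. Its target has no other homology below degree $2m$. The usual induction gives a natural null-homotopy in degrees below $2m$. This is an identity between combinations of matrices, so it holds for $W$. Now evaluate $c$ on it.
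\end{proof}

\begin{cor}\label{cor:scale}
Let $c\in C^n(W;I)$ be a cocycle.
\begin{enumerate}
\item If $c$ vanishes on $K_1(W)$ then it is a coboundary.
\item $c$ is cohomologous to a cocycle $c'$ with $|c'_i(x)|\le C\|x\|$ for all $i$ and $x$.
\end{enumerate}
\end{cor}

\begin{proof}
By Lemma \ref{lem:add} we have $c(2x)-2c(x)=\delta h(x)$ with $h=H^*c$.

(1) Here $h$ vanishes on $K_\eta(W)$ for some $\eta>0$. So $b(x)=\sum_{l\ge1}2^{l-1}h(2^{-l}x)$ is a finite sum on each ball. The sum for $\delta b$ telescopes to $c$.

(2) Let $h'$ be $h$ truncated at the levels $\pm\|h\|_1$, and let $h''=h-h'$. Then $h'$ is bounded and $h''$ vanishes on $K_1(W)$. The cochain
\[
u(x)=-\sum_{l\ge0}2^{-l-1}h'(2^lx)+\sum_{l\ge1}2^{l-1}h''(2^{-l}x)
\]
satisfies $u(2x)-2u(x)=h(x)$. Hence $c'=c-\delta u$ satisfies $c'(2x)=2c'(x)$, and we may take $C=2\|c'\|_1$.
\end{proof}

\section{Measures}

Let $M^r_e$ be the space of Radon measures on $K_r(W)_e$. These form a simplicial Banach space, with differential $\partial$ adjoint to $\delta$. The normalisation theorem underlying the Dold--Kan correspondence (\cite{GJ}, III.2) gives a chain projection $\pi$ onto the Moore complex and a homotopy $\sigma$ with $1-\pi=\partial\sigma+\sigma\partial$. Both are integer combinations of simplicial operators, so their norms are bounded in terms of the degree. The barycentre is a weak* continuous simplicial linear map $\bary:M^r_\bullet\to K(W)_\bullet$.

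\begin{defn}
A cycle $z\in M^r_e$ is \textbf{balanced} if $\bary(\pi z)=0$. A \textbf{centred pair} of degree $e$ is a pair $(\mu,\nu)$ of probability measures on $K_1(W)_e$, both with barycentre $0$, such that $d_{a*}\mu=d_{a*}\nu$ for every $a$.
\end{defn}

The balanced cycles form a weak* closed subspace. The Moore complex of $K(W)$ is concentrated in degree $m$, so this subspace contains all boundaries, and contains all cycles when $e\ne m$.

Given a centred pair and a finite set $V$, consider the measure
\[
z^V=\mu^{\otimes V}-\nu^{\otimes V}\quad\text{on }K_1(W)_e^V .
\]
All its faces vanish, its barycentre is $0$, and each of its marginals is $\mu-\nu$. For $x=(x_v)$ write $\bar x=\E_vx_v$. Under either product measure, a weak* continuous linear functional of $\bar x$ has mean $0$ and variance $O(1/|V|)$. Therefore
\begin{equation}\label{eq:lln}
\bar x\to0\ \text{ in probability for the weak* topology, as }|V|\to\infty .
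\end{equation}

\begin{lem}\label{lem:meas}
Let $m\le e\le n$.
\begin{enumerate}
\item If $z\in M^1_e$ is a balanced cycle, then $\pi z=\|\pi z\|(\mu-\nu)$ for a centred pair $(\mu,\nu)$.
\item Every scalar cocycle of degree $e$ vanishes on the balanced cycles of $M^r_e$, for every $r$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) All faces of $\pi z$ vanish, so its total mass is zero. Thus $\pi z=\frac12\|\pi z\|(\mu_0-\nu_0)$, where $\mu_0$ and $\nu_0$ are probability measures with the same faces and the same barycentre $x$. Average each of them with the point mass at $-x$.

(2) By rescaling we may take $r=1$. Since $z=\pi z+\partial\sigma z$, it is enough to treat $z=\mu-\nu$ for a centred pair. Apply Lemma \ref{lem:add} with $k=|V|$ and all $q_a=1/|V|$, and integrate against the cycle $z^V$. We get
\[
\int c(\bar x)\,dz^V=\E_v\int c(x_v)\,dz^V=c(\mu-\nu).
\]
The left-hand side tends to $0$ by \eqref{eq:lln}.
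\end{proof}

\section{An Averaging Criterion}

For a finite set $V$, let $W_V$ be the Smith space of mean zero functions $V\to W$ with the supremum norm. A simplex of $K(W_V)$ is a mean zero function $f$ from $V$ to the simplices of $K(W)$. For a cochain $c$ on $K(W)$ put
\[
c^V(f)=\E_v\,c(f(v)).
\]
This operation commutes with $\delta$.

\begin{prop}\label{prop:crit}
Let $\mathcal V$ be a sequence of finite sets whose sizes tend to infinity. Suppose that for every cocycle $c\in C^n(W;\N)$ there are scalar cochains $\beta_{i,V}\in C^{n-1}(W_V)$, for $i\in\N$ and $V\in\mathcal V$, such that
\[
\delta\beta_{i,V}=c_i^V,\qquad\sup_{i,V}\|\beta_{i,V}\|_2<\infty .
\]
Then $\Ext^j_{\Cond}(W,\ell_\infty(I))=0$ for every set $I$.
\end{prop}

\begin{proof}
\emph{Step 1.} We claim that there are $R,C\ge1$ such that
\begin{equation}\label{eq:est}
|b(\mu-\nu)|\le C\|\delta b\|_R
\end{equation}
for all scalar $b\in C^{n-1}(W)$ and all centred pairs of degree $n-1$.

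If not, there are cochains $b_i$ and centred pairs $(\mu_i,\nu_i)$ with $\|\delta b_i\|_i\le1$ and $b_i(\mu_i-\nu_i)=i$. The family $(\delta b_i)$ is bounded on every ball, so the hypothesis applies to it. Let $p$ be the map $(x_v)\mapsto(x_v-\bar x)$. Then $p_*z_i^V$ is a balanced cycle on $K_2(W_V)$ of norm at most $2$. The cochain $b_i^V-\beta_{i,V}$ is a cocycle, so it vanishes on this cycle by Lemma \ref{lem:meas}. Hence the numbers
\[
b_i^V(p_*z_i^V)=\E_v\int b_i(x_v-\bar x)\,dz_i^V
\]
are bounded independently of $i$ and $V$. For fixed $i$ they tend to $b_i(\mu_i-\nu_i)=i$ as $|V|\to\infty$, by \eqref{eq:lln} and uniform continuity. This is a contradiction.

\emph{Step 2.} Let $z\in M^1_{n-1}$ be a balanced cycle. From $z=\pi z+\partial\sigma z$, Lemma \ref{lem:meas}(1) and \eqref{eq:est} we obtain
\[
|b(z)|\le C'\|\delta b\|_R\|z\| ,
\]
with $C'$ independent of $b$ and $z$. The balanced cycles are weak* closed. So the restriction of $b$ to $K_1(W)_{n-1}$ lies within distance $C'\|\delta b\|_R$ of the continuous functions which annihilate them. Such functions annihilate boundaries, and hence are killed by $\delta$. We conclude that there is a continuous $b'$ on $K_1(W)_{n-1}$ with $\delta b'=\delta b$ on $K_1(W)_n$ and $\sup|b'|\le2C'\|\delta b\|_R$.

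\emph{Step 3.} Let $c$ be a scalar cocycle of degree $n$. Since $n\ne m$, it vanishes on all cycles of $M^R_n$ by Lemma \ref{lem:meas}. By the Hahn--Banach theorem it is a uniform limit of coboundaries on $K_R(W)$. So we can write $c=\sum_l\delta b_l$ on $K_R(W)$ with $\sum_l\|\delta b_l\|_R\le2\|c\|_R$. By Step 2, $\sum_lb_l'$ is a primitive of $c$ on $K_1(W)$, bounded by $4C'\|c\|_R$.

Now let $c\in C^n(W;I)$ be a cocycle. Apply this to each $c_i$ and extend the primitives by Tietze's theorem. We find that $c$ is cohomologous to a cocycle vanishing on $K_1(W)$. Corollary \ref{cor:scale}(1) and Proposition \ref{prop:cochains} finish the proof.
\end{proof}

\chapter{The Comparison Theorem}\label{ch:comp}

In this chapter we verify the averaging criterion. For spaces of non-trivial type we use independent sampling. For preduals of von Neumann algebras we use expanders and an induction on the degree.

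\section{Spaces of Non-Trivial Type}

\begin{prop}\label{prop:type}
A Banach space $Y$ of non-trivial type is comparable.
\end{prop}

\begin{proof}
Fix $j$, let $W=Y^\vee$, and let $c\in C^n(W;\N)$ be a cocycle. If $c$ changes by $\delta u$ then $c^V$ changes by $\delta(u^V)$, and $\|u^V\|_2\le\|u\|_2$. So by Corollary \ref{cor:scale}(2) we may assume that $|c_i(x)|\le C\|x\|$. We drop the index $i$, since all estimates are uniform in it.

For a mean zero function $f:V\to K(W)_e$ put $|f|=(\E_v\|f(v)\|^2)^{1/2}$, and define a mean zero function on $V^k$ by
\[
\Theta f(v_1,\dots,v_k)=\frac1k\sum_af(v_a).
\]
The spaces $K(W)_{n-1}$ and $K(W)_n$ have non-trivial type. By Theorem \ref{A:type} we can fix $k$, independent of $V$, such that $|\Theta f|\le\frac12|f|$ in both degrees.

Let $h=H^*c$ be given by Lemma \ref{lem:add} with all $q_a=1/k$. Then $|h(x_1,\dots,x_k)|\le C'\max_a\|x_a\|$. Put
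\[
h_V(f)=\E_{(v_1,\dots,v_k)}\,h(f(v_1),\dots,f(v_k)).
\]
We have $|h_V(f)|\le C'k|f|$ and $c^{V^k}\circ\Theta-c^V=\delta h_V$. Writing $V_l=V^{k^l}$, the series
\[
\beta_V=-\sum_{l\ge0}h_{V_l}\circ\Theta^l
\]
converges uniformly on balls, and $\|\beta_V\|_2\le4C'k$. Moreover $\delta\beta_V=c^V-\lim_lc^{V_l}\circ\Theta^l=c^V$. Thus Proposition \ref{prop:crit} applies.
\end{proof}

\section{Expansive Spaces}

Let $\Gamma=SL_3(\Z)$, with a finite generating set $S$. It acts transitively on $V_p=SL_3(\mathbb F_p)$ for each prime $p$. Let $\Omega=\bigsqcup_pV_p$. For a Banach space $Y$ put $L(Y)=\ell_1(\Omega;Y)$, and let $\av$ be the projection which averages over each $V_p$. Define
\[
\nabla:L(Y)\to L(Y)^S,\qquad\nabla f=(sf-f)_{s\in S},
\]
where finite powers carry the $\ell_1$-norm. The adjoint of $\nabla$ is
\[
(\dv g)(v)=\sum_{s\in S}\big(g_s(sv)-g_s(v)\big).
\]
Fix a non-principal ultrafilter $\mathcal U$ on $\N$.

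\begin{defn}
A Banach space $Y$ is \textbf{expansive} if
\begin{enumerate}
\item[(P)] there is a $C$ such that $\|f-\av f\|\le C\|\nabla f\|$ for all $f\in L(Y)$, and
\item[(L)] the ultrapower $L(Y)_{\mathcal U}$ is $L$-embedded.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:predual}
The predual $Y$ of a von Neumann algebra $\mathcal M$ is expansive.
\end{prop}

\begin{proof}
$L(Y)$ is the predual of $\ell_\infty(\Omega;\mathcal M)$, so (L) follows from Theorem \ref{A:vN}(1).

Suppose that (P) fails. Then there are unit vectors $f_l$ with $\av f_l=0$ and $\nabla f_l\to0$. The Mazur map $L(Y)\to\ell_2(\Omega;L_2(\mathcal M))$ acts pointwise on $\Omega$. So it commutes with $\Gamma$ and identifies the invariant vectors of the two spaces. By Theorem \ref{A:vN}(2) the images of the $f_l$ are almost invariant. By property (T) their distance to the invariant unit vectors tends to $0$. Applying the inverse Mazur map, we get invariant unit vectors $g_l$ with $f_l-g_l\to0$. But then $g_l=\av(g_l-f_l)\to0$, which is absurd.
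\end{proof}

If $Y$ satisfies (P) then $\nabla$ has closed range. So there is an exact sequence
\begin{equation}\label{eq:ses}
0\to L(Y)/\av L(Y)\xrightarrow{\ \nabla\ }L(Y)^S\to Y'\to0
\end{equation}
which defines a Banach space $Y'$.

\begin{prop}\label{prop:closed}
If $Y$ is expansive then so is $Y'$.
\end{prop}

\begin{proof}
Let $G=\ell_1(\Omega\times\Omega;Y)_{\mathcal U}$. It is isometric to $L(Y)_{\mathcal U}$, and hence $L$-embedded. The two variables give two commuting isometric actions of $\Gamma$. Let $D:G\to G^S$ be induced by $\nabla$ in the second variable. Since $\nabla$ is open onto its range, $D$ has closed range $N$, and $L(Y')_{\mathcal U}=G^S/N$ isometrically.

Let $P$ be the $L$-projection of $G^{**}$ onto $G$. It is unique, so it commutes with the bidual of every surjective linear isometry of $G$. Letting $P$ act diagonally on $(G^S)^{**}$, we get $PD^{**}=D^{**}P$. As $N^{\perp\perp}$ is the range of $D^{**}$, it follows that $P(N^{\perp\perp})=N$. Thus $P$ restricts to an $L$-projection of $N^{**}$ onto $N$. It also induces an $L$-projection of $(G^S/N)^{**}=(G^S)^{**}/N^{\perp\perp}$ onto $G^S/N$. So $N$ and $G^S/N$ are both $L$-embedded, and (L) holds for $Y'$.

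From now on $\Gamma$ and $\av$ act in the first variable. Suppose that (P) fails for $Y'$. Then $G^S/N$ contains an invariant unit vector $f$ with $\av f=0$. The preimage of $f$ in $G^S$ is a translate of $N$, on which $\Gamma$ acts by affine isometries with bounded orbits. By Theorem \ref{A:BGM} it contains an invariant vector $g$. Now (P) passes from $Y$ to $\ell_1$-sums of copies of $Y$, and the inequality persists in the ultrapower. Hence $g=\av g$. This gives $f=\av f=0$, a contradiction.
\end{proof}

\begin{prop}\label{prop:expansive}
Every expansive space is comparable.
\end{prop}

\begin{proof}
We show by induction on $j\geq 1$ that $\Ext^j_{\Cond}(Y^\vee,\ell_\infty(I))=0$ for all expansive $Y$ and all $I$. Let $W=Y^\vee$. The dual of \eqref{eq:ses} is
\[
0\to Y'^\vee\to\mathbb W_1\xrightarrow{\ \dv\ }\mathbb W_0\to0 ,
\]
where $\mathbb W_1$ is the space of bounded functions $\Omega\times S\to W$, and $\mathbb W_0$ is the $\ell_\infty$-sum of the spaces $W_{V_p}$.

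For every set $J$ the map
\[
\dv^*:\Ext^j(\mathbb W_0,\ell_\infty(J))\to\Ext^j(\mathbb W_1,\ell_\infty(J))
\]
is injective. For $j\ge2$ this follows from Proposition \ref{prop:closed} and the inductive hypothesis for $Y'$. For $j=1$ it holds because every operator $\ell_1(J)\to Y'$ lifts to $L(Y)^S$.

Let $c\in C^n(W;\N)$ be a cocycle, and let $J$ be the set of pairs $(i,p)$. Composing each $c_i^{V_p}$ with the projection $\mathbb W_0\to W_{V_p}$ gives a cocycle $\tilde c\in C^n(\mathbb W_0;J)$. Apply Lemma \ref{lem:add} to the $2|S|$ terms of $\dv g$, with coefficients $\pm1$. We obtain
\[
c_i^{V_p}(\dv g)=\sum_{s\in S}\E_{v\in V_p}\big(c_i(g_s(sv))-c_i(g_s(v))\big)+\delta h_{i,p}(g).
\]
Here $h_{i,p}(g)$ is the average over $v\in V_p$ of $H^*c_i$, evaluated at those $2|S|$ terms, so $(h_{i,p})\in C^{n-1}(\mathbb W_1;J)$. The sum over $s$ is zero, because $s$ permutes $V_p$.

Thus $\dv^*\tilde c$ is a coboundary. By injectivity and Proposition \ref{prop:cochains}, so is $\tilde c$. Restricting a primitive to the summands $W_{V_p}$ gives the cochains required in Proposition \ref{prop:crit}.
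\end{proof}

\section{The Main Theorem}

\begin{thm}\label{thm:main}
Let $Y$ be a Banach space which has non-trivial type or is the predual of a von Neumann algebra. Then $Y$ is comparable, and
\[
\Ext^n_{\Ban}(Z,Y)\cong\Ext^n_{\Cond}(Y^\vee,Z^\vee)
\]
for all Banach spaces $Z$ and all $n\geq0$.
\end{thm}

\begin{proof}
Combine Propositions \ref{prop:type}, \ref{prop:predual} and \ref{prop:expansive} with Proposition \ref{prop:shift}.
\end{proof}

A direct summand of a comparable space is comparable. In particular this holds for the real spaces $L_1(\mu)$ and for all projective Banach spaces.

\begin{cor}\label{cor:compact}
The functor $(-)^\vee:D^b(\Ban)^{op}\to D(\Cond)$ is fully faithful on the triangulated subcategory generated by the comparable spaces. This subcategory contains all bounded complexes of projective Banach spaces.
\end{cor}

\begin{proof}
This follows from Proposition \ref{prop:shift} and the five lemma.
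\end{proof}

Here $D^b(\Ban)$ is a full subcategory of $D(\Ind(\Ban))$, since morphisms in both are computed by resolutions by the spaces $\ell_1(I)$.

\begin{rem}\label{rem:complex}
The same results hold for complex Banach spaces, with $\Cond$ replaced by condensed $\Z[i]$-modules. Indeed the complex space $\ell_\infty(I)$ is coinduced from the real one along $\Z\to\Z[i]$, so the required vanishing follows by adjunction.
\end{rem}

\chapter{The Three-Space Problem}\label{ch:three}

In this chapter we turn to $K$-spaces. A \textbf{quasi-linear functional} on $X$ is a function $F:X\to\R$ such that
\[
F(\lambda x)=\lambda F(x),\qquad|F(x+y)-F(x)-F(y)|\le\|x\|+\|y\| .
\]

\section{$C^*$-Algebras}

\begin{thm}\label{thm:cstar}
If $X^*$ satisfies \textup{(P)} then $X$ is a $K$-space. In particular every $C^*$-algebra is a $K$-space.
\end{thm}

\begin{proof}
By duality, (P) gives a constant $C$ such that every mean zero $f:V_p\to X$ equals $\dv g$ for some $g$ with $\|g\|_\infty\le C\|f\|_\infty$. Let $F$ be quasi-linear. Expand $F(f(v))$ along the $2|S|$ terms of $\dv g$ and average over $v$. The main terms cancel, leaving
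\[
|\E_vF(f(v))|\le C'\|f\|_\infty ,
\]
with $C'$ independent of $p$.

Let $\sum x_u=0$ be a finite relation among non-zero vectors, normalised by $\sum\|x_u\|=1$. Put $n_u=\lfloor|V_p|\,\|x_u\|\rfloor$, with $p$ so large that every $n_u\ge1$. Let $f$ take the value $|V_p|x_u/n_u$ at $n_u$ points for each $u$, and the value $0$ elsewhere. Then $f$ has mean zero, $\|f\|_\infty\le2$, and $\E_vF(f(v))=\sum F(x_u)$. By homogeneity we conclude that
\[
\Big|\sum F(x_u)\Big|\le2C'\sum\|x_u\|\quad\text{whenever }\sum x_u=0 .
\]
Therefore $x\mapsto\inf\{\sum(F(x_u)+2C'\|x_u\|):\sum x_u=x\}$ is finite and sublinear. A linear functional $\ell$ below it satisfies $|F(x)-\ell(x)|\le2C'\|x\|$. By Theorem \ref{A:K}, $X$ is a $K$-space.

The dual of a $C^*$-algebra is the predual of a von Neumann algebra, so the last claim follows from Proposition \ref{prop:predual}.
\end{proof}

\section{H\"older Spaces}

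Let $(M,d)$ be a metric space with base point $x_0$, and let $0<\theta\le\frac12$. Denote by $\Lambda_\theta(M)$ the space of real functions vanishing at $x_0$ for which
\[
\|f\|=\sup_{x\ne y}\frac{|f(x)-f(y)|}{d(x,y)^\theta}<\infty .
\]
These spaces and their preduals are studied in \cite{Ka3}. The next proof combines two classical devices, Lipschitz regularisation and Riesz products.

\begin{prop}\label{prop:holder}
For all $y_1,\dots,y_k\in\Lambda_\theta(M)^*$,
\[
\sum_a\|y_a\|\le20\,k^{(1+\theta)/2}\;\E\Big\|\sum_a\varepsilon_ay_a\Big\| .
\]
\end{prop}

\begin{proof}
Let $f_1,\dots,f_k$ lie in the unit ball of $\Lambda_\theta(M)$. We construct functions $\Phi_\varepsilon$, for $\varepsilon\in\{\pm1\}^k$, with
\[
\|\Phi_\varepsilon\|\le20\,k^{(1+\theta)/2},\qquad\E[\varepsilon_a\Phi_\varepsilon]=f_a .
\]
This suffices, since then $\sum_ay_a(f_a)=\E\big[(\sum_a\varepsilon_ay_a)(\Phi_\varepsilon)\big]$.

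For $l\in\Z$ put $r_l=2^{l/\theta}$, and define
\[
f_a^l(x)=\inf_{y}\big(f_a(y)+2^ld(x,y)/r_l\big).
\]
We have $t^\theta\le2^l+2^lt/r_l$ for all $t\ge0$, so $0\le f_a-f_a^l\le2^l$. Also $f_a^l$ is $2^l/r_l$-Lipschitz. Put $g_a^l=2^{-l-1}(f_a^l-f_a^{l+1})$. Then $g^l=(g^l_a)_a$ maps $M$ into $[-1,1]^k$ and is $1/r_l$-Lipschitz for the supremum norm. Moreover
\[
f_a(x)=\sum_{l\in\Z}2^{l+1}\big(g_a^l(x)-g_a^l(x_0)\big).
\]

For $t\in[-1,1]^k$ consider the Riesz product
\[
\Psi_\varepsilon(t)=\sqrt k\;\mathrm{Im}\prod_{a=1}^k\Big(1+\frac{i\varepsilon_at_a}{\sqrt k}\Big).
\]
It satisfies $\E[\varepsilon_a\Psi_\varepsilon(t)]=t_a$ and $|\Psi_\varepsilon|\le\sqrt{ek}$. Each of its partial derivatives is bounded by $\sqrt e$. Define
\[
\Phi_\varepsilon(x)=\sum_{l\in\Z}2^{l+1}\big(\Psi_\varepsilon(g^l(x))-\Psi_\varepsilon(g^l(x_0))\big).
\]
With $\rho=\sqrt k\,d(x,y)$ we get
\[
|\Phi_\varepsilon(x)-\Phi_\varepsilon(y)|\le\sqrt{ek}\sum_l2^{l+1}\min(2,\rho/r_l)\le12\sqrt{ek}\,\rho^\theta .
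\]
Indeed the terms with $r_l\le\rho$ contribute at most $8\rho^\theta$. The others decrease with ratio $2^{1-1/\theta}\le\frac12$ and contribute at most $4\rho^\theta$. So the series converges, and $\Phi_\varepsilon$ has both required properties.
\end{proof}

\begin{cor}\label{cor:cotype}
$\Lambda_\theta(M)^*$ has cotype $q$ for every $q>2/(1-\theta)$.
\end{cor}

\begin{proof}
If the space contains $\ell_q^k$ uniformly, the proposition gives $1\le(1+\theta)/2+1/q$. Now apply Theorem \ref{A:MP}.
\end{proof}

\begin{rem}
Evaluation embeds $(M,d^\theta)$ isometrically in $\Lambda_\theta(M)^*$. Take $M=\ell_\infty$. Then every finite connected graph maps into one fixed space of finite cotype, with edges of length $1$ and with vertices at graph distance $r$ sent to points at distance $r^\theta$. Hence no sequence of bounded degree graphs is an expander with respect to all spaces of finite cotype. The existence of such a sequence is asked in \cite{MN}. We do not know an earlier source for Proposition \ref{prop:holder} or for this consequence.
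\end{rem}

\section{A Counterexample to Kalton's Conjecture}

For an integer $L\ge55$ put $N=2^L$ and $\theta_L=(\log L)^{-1/2}$. Then $\theta_L\le\frac12$, $\theta_L\to0$ and $L^{\theta_L}\to\infty$. Let
\[
M_L=\{0,1/L,\dots,1\}^N
\]
with the supremum metric and base point $0$, and let $X_L=\Lambda_{\theta_L}(M_L)$. This space is finite dimensional. The functions
\[
x_u(t)=t_u-\frac1N\sum_{w=1}^Nt_w\qquad(1\le u\le N)
\]
are non-zero, have norm at most $2$ in $X_L$, and add up to zero.

\begin{prop}\label{prop:ql}
There are continuous quasi-linear functionals $F_L$ on $X_L$ such that $\frac1N\sum_uF_L(x_u)\to\infty$ as $L\to\infty$.
\end{prop}

\begin{proof}
Write $\theta=\theta_L$. Let $\mathcal F$ be the vector space generated by symbols $[x]$, for $x\in X_L$, subject to $[\lambda x]=\lambda[x]$. It is the direct sum of the lines in $X_L$. Let $\mathcal R$ be the subspace of finite sums
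\[
\sum_\tau\big([a_\tau]+[b_\tau]+[c_\tau]\big),\qquad a_\tau+b_\tau+c_\tau=0 .
\]
The \emph{cost} of such a sum is $\sum_\tau(\|a_\tau\|+\|b_\tau\|+\|c_\tau\|)$. The infimum of the costs is a seminorm on $\mathcal R$. The element $\sum_u[x_u]$ lies in $\mathcal R$. We claim that every representation of it has cost
\begin{equation}\label{eq:cost}
\kappa\ge(L^\theta-2)N .
\end{equation}

Fix a representation. Call the triples $\tau$ and the indices $u$ \emph{nodes}. A triple has one \emph{leg} for each non-zero entry, and the leg carries that entry. The node $u$ has a single leg, carrying $-x_u$. Let $v_h$ be the vector carried by the leg $h$, and let $e_h=v_h/\|v_h\|$. On each line the vectors $v_h$ add up to zero. So there is a symmetric matrix $w(h,h')\ge0$ with row sums $\|v_h\|$ which vanishes unless $e_{h'}=-e_h$.

From any node we grow a random rooted tree. At the start all legs of the root are free. Each free leg $h$ independently selects a leg $h'$ with probability $w(h,h')/\|v_h\|$. A new copy of the node owning $h'$ is attached by joining $h$ to $h'$, and its other legs become free. All degrees in the tree are at most $3$, and the copies of the nodes $u$ are leaves.

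For a vertex $o$ of such a tree, define $t(o)\in M_L$ by
\[
t(o)_u=\max\Big(0,\ 1-\frac1L\,\mathrm{dist}(o,\{\text{copies of }u\})\Big).
\]
This depends only on the ball of radius $L$ about $o$. Adjacent vertices have images at distance at most $1/L$. If $o$ is a copy of $u$, then $t(o)_u=1$ and at most $2^{L-1}$ coordinates of $t(o)$ are non-zero. In that case $x_u(t(o))\ge\frac12$.

Let $o_h$ be the root of the tree grown from the owner of $h$, and consider
\[
J=\sum_h\E\,v_h(t(o_h)).
\]
The legs of a triple contribute $0$ in total, and the leg of each $u$ contributes at most $-\frac12$. So $J\le-N/2$.

Next condition on the partner $h'$ of $h$. The resulting tree is an edge joining $h$ to $h'$, with the other legs at both ends growing independently. Its law is symmetric in $h$ and $h'$. Call its two ends $o$ and $o'$. Since $e_{h'}=-e_h$,
\[
J=\frac12\sum_{h,h'}w(h,h')\;\E\big[e_h(t(o))-e_h(t(o'))\big].
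\]
Each $e_h$ has H\"older norm $1$, so $|J|\le\frac12L^{-\theta}(\kappa+2N)$. This proves \eqref{eq:cost}.

By the Hahn--Banach theorem there is a linear functional on $\mathcal R$, dominated by the seminorm, whose value at $\sum_u[x_u]$ is at least $(L^\theta-2)N$. Extend it linearly to $\mathcal F$ and divide by $2$. We obtain a quasi-linear $F$ on $X_L$ with $\sum_uF(x_u)\ge(L^\theta-2)N/2$.

It remains to arrange continuity. Expanding in a basis shows that $|F(x)|\le B\|x\|$ for some $B$. Quasi-linearity then gives $|F(x)-F(x')|\le2$ for all sufficiently close unit vectors $x,x'$. A partition of unity yields a continuous function on the sphere within $2$ of $F$. Take its odd part and extend homogeneously to get $F'$. Then $F_L=F'/5$ is continuous and quasi-linear, and $\sum_uF'(x_u)\ge\sum_uF(x_u)-4N$.
\end{proof}

\begin{thm}\label{thm:counter}
There is a separable Banach space $X$ with the following properties.
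\begin{enumerate}
\item $Y=X^*$ has cotype $q$ for every $q>2$.
\item $X$ is not a $K$-space.
\item $\Ext^1_{\Cond}(Y^\vee,\R)\ne0$.
\end{enumerate}
\end{thm}

\begin{proof}
Choose $L_1<L_2<\cdots$ such that the average in Proposition \ref{prop:ql} is at least $4^l$ for $L=L_l$. Let $X$ be the $c_0$-sum of the spaces $X_{L_l}$. Then $Y$ is the $\ell_1$-sum of their duals, and $Y^*$ is their $\ell_\infty$-sum.

Fix $\theta>0$. All but finitely many summands of $Y$ satisfy the inequality of Proposition \ref{prop:holder} with this $\theta$. The others are finite dimensional, and satisfy it with a larger constant. Summing, we see that $Y$ satisfies it with a constant depending on $\theta$. As in Corollary \ref{cor:cotype}, this proves (1).

For $x=(x_l)$ and $y=(y_l)$ in $Y^*$ put
\[
\omega(x,y)=\sum_l2^{-l}\big(F_{L_l}(x_l+y_l)-F_{L_l}(x_l)-F_{L_l}(y_l)\big).
\]
This is a symmetric $2$-cocycle. It is homogeneous, weak* continuous on balls, and bounded by $\|x\|+\|y\|$. The group law
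\[
(x,\lambda)+(y,\mu)=(x+y,\ \lambda+\mu+\omega(x,y))
\]
makes $Y^\vee\times\R$ a condensed extension of $Y^\vee$ by $\R$. With componentwise scalar multiplication and the quasi-norm $\|x\|+|\lambda|$, it also makes $X\times\R$ a quasi-Banach extension of $X$ by $\R$.

Suppose that either extension splits. Then there is a function $G:X\to\R$, bounded on balls, with $G(x+y)=G(x)+G(y)+\omega(x,y)$. On the summand $X_{L_l}$ the function $G-2^{-l}F_{L_l}$ is additive. The vectors $x_u$ in this summand add up to zero, so
\[
\E_u\,G(x_u)=2^{-l}\,\E_u\,F_{L_l}(x_u)\ge2^l .
\]
Since $\|x_u\|\le2$, this is impossible for large $l$. This proves (2) and (3).
\end{proof}

\appendix
\chapter{Results on Banach Spaces}\label{app}

Here we state the theorems quoted in the text. For type and cotype we follow \cite{DJT}.

\section{Type and Cotype}

\begin{thm}[\cite{DJT}, Chapters 11 and 13]\label{A:type}
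A Banach space has non-trivial type if and only if its dual does. If $X$ has type $p\in(1,2]$, there is a $C$ such that
\[
\big(\E\|\xi_1+\dots+\xi_k\|^2\big)^{1/2}\le Ck^{1/p}\big(\E\|\xi_1\|^2\big)^{1/2}
\]
for all independent, identically distributed, mean zero $X$-valued random variables $\xi_a$.
\end{thm}

\begin{thm}[Maurey--Pisier \cite{MP}]\label{A:MP}
Let $Y$ be infinite dimensional, and let $q\in[2,\infty]$ be the infimum of its cotypes. Then $Y$ contains the spaces $\ell_q^k$ uniformly.
\end{thm}

\section{$L$-Embedded Spaces}

An \textbf{$L$-projection} is a projection $P$ with $\|x\|=\|Px\|+\|x-Px\|$ for all $x$. It is determined by its range (\cite{HWW}, I.1.2). A Banach space is \textbf{$L$-embedded} if it is the range of an $L$-projection on its bidual.

\begin{thm}[\cite{BGM}, Theorem A]\label{A:BGM}
Let $A$ be a non-empty bounded subset of an $L$-embedded space. Then some point of the space is fixed by every isometry which preserves $A$.
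\end{thm}

\begin{thm}\label{A:vN}
Let $\mathcal M$ be a von Neumann algebra.
\begin{enumerate}
\item The predual $\mathcal M_*=L_1(\mathcal M)$ is $L$-embedded (\cite{HWW}, IV.1.1). Each of its ultrapowers is again the predual of a von Neumann algebra (Groh; see \cite{Ray}).
\item The Mazur map $u|x|\mapsto u|x|^{1/2}$ is a uniform homeomorphism from the unit sphere of $L_1(\mathcal M)$ onto that of the Hilbert space $L_2(\mathcal M)$ (\cite{Ray,Ric}).
\end{enumerate}
\end{thm}

We also use Kazhdan's theorem that $SL_3(\Z)$ has property (T) \cite{BHV}. In any of its unitary representations, the distance from $f$ to the invariant vectors is at most a constant times $\sum_{s\in S}\|sf-f\|$.

\section{$K$-Spaces}

\begin{thm}[Kalton \cite{Ka1}]\label{A:K}
A Banach space $X$ is a $K$-space if and only if, for every quasi-linear functional $F$ on $X$, there are a linear map $\ell:X\to\R$, not necessarily continuous, and a constant $C$ with $|F(x)-\ell(x)|\le C\|x\|$ for all $x$.
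\end{thm}

\backmatter
\end{document}
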